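\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\BS}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Norm}[1]{\lVert#1\rVert}
\newcommand{\logeps}{\lvert\log\eps\rvert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Desingularization of vortex filaments]{Desingularization of moving vortex filaments for the Euler equation in an ambient potential flow}
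\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any smooth embedded closed curve moving by the binormal flow on a compact time interval, we construct smooth solutions of the unforced Euler equation in $\R^3$ whose vorticity fills a tube of radius $\eps$ and converges to the moving filament. No symmetry is assumed. The velocity is the Biot--Savart field of the tube plus a potential flow which grows at infinity. Near the filament this flow remains bounded, while the self-induced speed is of order $\logeps$. This proves a local form of the vortex filament conjecture. The proof combines an exponentially accurate approximate solution with an energy estimate for cores that rotate almost rigidly.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Singular filaments and the binormal flow}

The Euler equations in $\R^3$,
\begin{equation}\label{Euler}
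 \nabla\cdot\mathbf v=0,\qquad \mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla p,
\end{equation}
say that the vorticity $\omega=\curl\mathbf v$, viewed as a $2$-form, is carried by an incompressible flow. When $\omega$ has compact support,
\[
 \mathbf v=\BS[\omega]+\nabla h,\qquad
 \BS[\omega](x)=\frac1{4\pi}\int_{\R^3}\omega(x')\times\frac{x-x'}{\abs{x-x'}^3}\,dx',
\]
with $h$ harmonic. We call $\nabla h$ the \emph{ambient flow}.

The three-dimensional counterpart of a point vortex is a vortex filament. It is the measure $\kappa\,\gamma_s\,\delta_\gamma$, where $\kappa>0$ is the circulation, $\gamma$ is a curve parametrized by arclength and $\delta_\gamma$ is its length measure. If this measure is spread over a tube of radius $\eps$, the mean velocity on a cross-section is
\[
 \frac{\kappa}{4\pi}\logeps\,\gamma_s\times\gamma_{ss}+O(1).
\]
The remainder contains the field of the distant parts of the curve, as well as any bounded ambient flow. In the time variable $\tau=\frac{\kappa}{4\pi}\logeps\,t$, one is formally led to the binormal flow of L.\,S.\,Da Rios \cite{DaRios},
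\begin{equation}\label{BF}
 \gamma_\tau=\gamma_s\times\gamma_{ss}.
\end{equation}

We normalize the length to $2\pi$ and set $\T=\R/2\pi\mathbf Z$. A \emph{regular binormal flow} is a smooth solution $\gamma:\T\times I\to\R^3$ of \eqref{BF}, on an open interval $I\supset[0,T]$, such that $\abs{\gamma_s}=1$ and each $\gamma(\cdot,\tau)$ is injective. We call it \emph{analytic} if it extends to a smooth map on $\{\abs{\im s}<r_0\}\times I$ which is holomorphic in $s$, for some $r_0>0$.

\subsection{Desingularization of filaments}

In the plane, moving point vortices are limits of classical solutions (C.\,Marchioro and M.\,Pulvirenti \cite{MP}). D.\,Smets and J.\,Van Schaftingen \cite{SVS} approximated stationary point vortices in an ambient potential flow by stationary classical solutions whose vorticity is supported in discs of radius $O(\eps)$, and they pointed out the lack of a three-dimensional counterpart. For general filaments, the corresponding problem is the \emph{vortex filament conjecture} \cite{JS,DPMW}: every regular binormal flow should be the limit of the vorticities of smooth solutions of \eqref{Euler}. We prove the following.

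\begin{theorem}\label{thmMain}
Let $\gamma$ be a regular binormal flow and let $\kappa>0$. There exist $c,C>0$ such that, for every small $\eps>0$, there are a $C^\infty$ solution $(\mathbf v_\eps,p_\eps)$ of \eqref{Euler} on $\R^3\times[0,\frac{4\pi T}{\kappa\logeps}]$ and closed curves $\gamma_\eps(\cdot,\tau)$ with
\[
 \Norm{\gamma_\eps-\gamma}_{C^k(\T\times[0,T])}=O(\logeps^{-1})\quad\text{for every $k$},
\]
which have the following properties. Let $\tau=\frac\kappa{4\pi}\logeps\,t$, let $d$ be the distance to $\gamma_\eps(\T,\tau)$, and let $\mathbf t$ be the unit tangent at the nearest point.
\begin{enumerate}
\item[(i)] The vorticity is $\omega_\eps=\frac{\kappa}{\pi\eps^2}\chi_\eps\,(\mathbf t+O(\eps))$, where $0\le\chi_\eps\le1$, $\chi_\eps=1$ for $d\le\eps-C\eps^2$, and $\chi_\eps=0$ for $d\ge\eps+C\eps^2$.
\item[(ii)] One has $\mathbf v_\eps=\BS[\omega_\eps]+\nabla h_\eps$, where $h_\eps(\cdot,t)$ is a harmonic polynomial and
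\[
 \abs{\nabla h_\eps}\le C\quad\text{for } d\le c\logeps^{-1/10}.
\]
If $\gamma$ is analytic, this bound holds for $d\le c$.
\end{enumerate}
In particular, $\omega_\eps\rightharpoonup\kappa\,\gamma_s\,\delta_\gamma$ and $\abs{\omega_\eps}\rightharpoonup\kappa\,\delta_\gamma$ as measures, uniformly in $\tau\in[0,T]$.
\end{theorem}

The curve may have any shape and any knot type, and $T$ need not be small.

The conjecture is usually stated with $h_\eps=0$, and \emph{we do not prove it in that form}. Our ambient flow is constructed together with the solution. It is not estimated far from the filament, and the total energy is in general infinite. Theorem~\ref{thmMain} is the local form of the conjecture. By (ii), the ambient flow has the size of the terms discarded in the derivation of \eqref{BF}, and its integral in time along the path of a particle of the core is $O(\logeps^{-1})$. The limiting motion is thus entirely self-induced.

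As far as we know, the smooth solutions previously shown to follow \eqref{BF} all have a continuous symmetry, which reduces \eqref{Euler} to two dimensions. They concentrate on circles \cite{Fraenkel,BCM,dVVS}, possibly leapfrogging \cite{DPMW2} (see \cite{GHH} for time-periodic leapfrogging), or on helices \cite{DPMW}. The knotted tubes of A.\,Enciso and D.\,Peralta-Salas \cite{EPS} are stationary, and the vorticity is not concentrated in them. Without symmetry, R.\,L.\,Jerrard and C.\,Seis \cite{JS} derived \eqref{BF} under the assumption that the vorticity stays concentrated. Formal expansions are given in \cite{CT,Gilbert}. Related results exist for the Navier--Stokes \cite{FIV} and Gross--Pitaevskii \cite{PJMW} equations. The recent survey \cite{DMV} lists the Euler case as open.

The difficulty is that the core turns about $\eps^{-2}\logeps^{-1}$ times during the motion, so that the usual energy estimate multiplies errors by $\exp(C\eps^{-2}\logeps^{-1})$. Our proof has two main ingredients.

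The first is that, for perturbations which rearrange the vorticity, only the strain \emph{inside the core} matters. A straight Rankine vortex rotates rigidly and has no such strain. Bending it creates a strain of order $\eps^{-1}$, and the amplification drops to $\exp(C\eps^{-1}\logeps^{-1})$. For the straight vortex, the quantity that we estimate is V.\,Arnold's second variation of the energy in the rotating frame \cite{AK}. The rate $\eps^{-1}$ agrees with the curvature instability found by Y.\,Fukumoto and Y.\,Hattori \cite{FH}.

The second is an approximate solution whose error is smaller than the inverse of this amplification. We use coordinates adapted to the vortex surfaces, in the spirit of the Lagrangian mean theory \cite{AM}. As in averaging theory for analytic systems \cite{Neishtadt}, exponential accuracy comes from truncating at an order close to $\eps^{-1}$. The delicate modes are the axisymmetric area waves \cite{LA}.

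Section~\ref{secApprox} contains the approximate solution. In Section~\ref{secStab} we correct it into an exact vortex patch. In Section~\ref{secSmooth} we smooth the edge of the patch, using the striated regularity of \cite{Chemin,BC,GSR}, and prove Theorem~\ref{thmMain}. Two auxiliary constructions are placed in appendices. Our use of harmonic approximation is borrowed from \cite{GH,EPS}.

We close with a heuristic remark on the role of $h_\eps$. The distant parts of a filament stretch it unevenly, by a relative amount of order $\logeps^{-1}$. At the edge of a uniform core, this should create a strain much larger than $\eps^{-1}$. The ambient flow cancels this stretching. Removing it seems to require a stability theory for cores with differential rotation.

\section{Approximate vortex tubes}\label{secApprox}

In this section we construct a tube which solves the Euler equation up to an exponentially small error. After a change of the unit of time, $\kappa=2\pi$. We set
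\[
 \ell=\logeps,\qquad \sigma=\ell^{-1/10},\qquad \delta=\ell^{-2/3},\qquad N=\delta/\eps .
\]
We let $r=\sigma$ in general, and we let $r$ be a small positive constant if $\gamma$ is analytic. A function of $(s,\tau)$ depending on $\eps$ is \emph{tame} if it is holomorphic for $\abs{\im s}<3r$, $\abs{\im\tau}<3\sigma$, and if its derivatives of every order $k\ge0$ are bounded there uniformly in $\eps$.

In Appendix~\ref{appCurve} we construct tame maps $\gamma_\eps,n_1,n_2$, real for real arguments. They are periodic with respect to a lattice generated by $(2\pi,0)$ and $(O(1/\ell),T')$, with $T'$ fixed, and they have the following properties.
\begin{enumerate}
\item[(P1)] $(n_1,n_2,\partial_s\gamma_\eps)$ is a direct orthonormal frame, and $\abs{\gamma_\eps(s,\tau)-\gamma_\eps(s',\tau)}\ge c\abs{s-s'}$ for real arguments with $\abs{s-s'}\le\pi$.
\item[(P2)] $\partial_sn_1\cdot n_2=\partial_s\vartheta$, where $\vartheta$ is the sum of a tame periodic function and a linear function with bounded coefficients. We write $\Theta=\vartheta(s+2\pi,\tau)-\vartheta(s,\tau)$.
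\item[(P3)] $\frac\ell2\int_\T\partial_\tau\gamma_\eps\cdot\partial_s\gamma_\eps\,ds=2\pi n_0-\Theta$, where $n_0$ is the linking number of $\gamma_\eps$ with its push-off along $n_1$.
\item[(P4)] $\gamma_\eps-\gamma=O(1/\ell)$ in every $C^k(\T\times[0,T])$. Moreover $\partial_\tau\gamma_\eps-\partial_s\gamma_\eps\times\partial_s^2\gamma_\eps=O(1/\ell)$ for $\tau\in[0,T]$ and $\abs{\im s}<3r$.
\end{enumerate}

From now on, lengths are measured in units of $\eps$ and times in units of $\eps^2$. This leaves \eqref{Euler} unchanged. We write
\[
 s=\eps z,\qquad \tau=\mu t,\qquad \mu=\tfrac12\eps^2\ell,\qquad T_\eps=T/\mu,\qquad \Gamma(z,t)=\eps^{-1}\gamma_\eps(s,\tau).
\]
We identify $\C$ with $\R^2\times\{0\}$ and put $\e=(0,0,1)$. For $y\in\C$ we write $y=\abs ye^{i\theta}$ and $A=\abs y^2$. Let $E$ be the rotation matrix with columns $e_1,e_2,\Gamma_z$, where $e_1+ie_2=e^{i\vartheta}(n_1+in_2)$. Then $\partial_ze_1\cdot e_2=0$. The map $\Gamma+Ey$ is invariant under a lattice $\Lambda$ of translations of $(\theta,s,\tau)$. For fixed $a$ and small $\eps$, it embeds the solid torus $\cT_a$, defined as the quotient of $\{\abs y\le a\}\times\R$ by $(y,z)\mapsto(e^{i\Theta}y,z+2\pi/\eps)$.

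A function is \emph{negligible} if, for every $k$, its spatial $C^k$ norm is at most $\eps^{-C_k}e^{-\sigma N}$, uniformly in time. Vector fields in $\R^3$ are identified with $1$-forms and $2$-forms in the usual way.

\begin{theorem}\label{thmApprox}
For small $\eps$ there exist embeddings $X(\cdot,t):\cT_2\to\R^3$, functions $\Omega,W,q$ of $(A,z,t)$, and harmonic polynomials $h(\cdot,t)$, all smooth for $t\in[0,T_\eps]$, with the following properties. Define
\begin{gather*}
 D(t)=X(\cT_1,t),\qquad v\circ X=X_t+(1+\Omega)X_\theta+WX_z,\\
 \omega^a=\mathbf 1_{D(t)}\,X_*\bigl(dA\wedge(d\theta+q\,dz)\bigr).
\end{gather*}
\begin{enumerate}
\item[(i)] In every $C^k(\cT_2)$, one has $X=\Gamma+Ey+O(\eps)$, $v\circ X=\Gamma_t+E(iy)+O(\eps)$, $\Omega,W,q=O(\eps)$ and $W_z=O(\eps^2)$.
\item[(ii)] $q_t+(\Omega+qW)_z$ is negligible.
\item[(iii)] $v-\BS[\omega^a]-\nabla h$ is negligible on $D(t)$.
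\item[(iv)] $\abs{\nabla h}\le C\eps$ within distance $cr/\eps$ of $\Gamma$.
\end{enumerate}
\end{theorem}

The field $\omega^a$ is divergence-free in $\R^3$, since it is tangent to $\partial D(t)$. It is transported by $v$ exactly when the expression in (ii) vanishes.

\subsection{The equations in the moving frame}

Define $K$ and $M$ by $E^{-1}E_z=K\times{}$ and $E^{-1}E_t=M\times{}$. Then $K\cdot\e=0$, $EK=\Gamma_z\times\Gamma_{zz}$ and $E^{-1}\Gamma_{tz}=M\times\e$. We look for
\[
 X=\Gamma+EY,\qquad Y=y+\tilde Y,\qquad \tilde Y=\tfrac12\varrho\,y+\xi+\zeta\e,
\]
with $\varrho=\varrho(A,z,t)$ real, $\xi$ complex and $\zeta$ real. With $\nabla_z=\partial_z+K\times{}$, we have $X_z=ES$ and $v\circ X=\Gamma_t+EU$, where
\[
 S=\e+\nabla_zY,\qquad U=Y_t+M\times Y+(1+\Omega)Y_\theta+WS.
\]
The Jacobian of $X$ is $J=\det(\partial_1Y,\partial_2Y,S)$. The pull-back of $\curl v$ is the form $\mathcal C\,dy_1\wedge dy_2+\sum_{k}\mathcal P_k\,dy_k\wedge dz$, where
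\[
 \mathcal C=\partial_1U\cdot\partial_2Y-\partial_2U\cdot\partial_1Y,\qquad
 \mathcal P_k=\partial_kU\cdot S-(M\times\e+\nabla_zU)\cdot\partial_kY .
\]
Let $\Pi$ be the average of scalar functions over $\theta$, and let $\Pi^\perp=1-\Pi$. We define
\[
 q=\Pi(y\cdot\mathcal P)/(2A).
\]

Given a periodic vector function $b(s,\tau)$, Appendix~\ref{appHarm} provides a divergence-free and curl-free field $H[b]$ near $\Gamma$ which equals $b$ on $\Gamma$. We set
\[
 b_0=\Gamma_t-\tfrac\ell2EK,\qquad R=E^{-1}\bigl(v-\BS[\omega^a]-H[b_0+b]\bigr)\circ X,
\]
so that $b_0/(\eps\ell)$ is tame. The unknowns are $\xi,\zeta,\varrho,\Omega,W,b$, and the equations are
\begin{gather}
 \Pi^\perp J=0,\qquad \Pi^\perp\mathcal C=0,\qquad \Pi^\perp(iy\cdot\mathcal P)=0,\label{eqFast}\\
 \Pi\mathcal C=2,\qquad (\Pi J)_t+(W\,\Pi J)_z=0,\qquad q_t+(\Omega+qW)_z=0,\label{eqSlow}\\
 \Pi^\perp(R\cdot Y_\theta)=0,\qquad \Pi(R\cdot S)=0\qquad\text{on }\abs y=1.\label{eqBdry}
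\end{gather}

\subsection{Solution of the truncated system}

We solve these equations up to negligible errors by Brouwer's theorem. Step 1 defines a convex set $\mathcal K$. Steps 2 to 4 associate new values, marked by hats, to each element of $\mathcal K$.

\subsubsection{Step 1: Function spaces and first expansions}

For a series
\[
 f=\sum c_{\alpha\beta j\nu}\,y^\alpha\bar y^\beta e^{i(js+\nu\tau)},\qquad \alpha,\beta\ge0,\quad j,\nu\in\R,
\]
and for $k\ge0$, we set
\[
 \Norm f_k=\sum\abs{c_{\alpha\beta j\nu}}(1+\alpha+\beta)^k4^{\alpha+\beta}e^{r\abs j+\sigma\abs\nu},\qquad
 \Norm f_*=\Norm f_1+\Norm{f_\theta}_1 .
\]
These norms are submultiplicative, and $\Norm{\nabla_yf}_0\le C\Norm f_1$. We write $O_k$ and $O_*$ for bounds in them. On the circle $\abs y=1$ we use the Banach algebra $\cW$ with norm
\[
 \Bigl\lVert\sum c_{mj\nu}e^{i(m\theta+js+\nu\tau)}\Bigr\rVert_\cW=\sum\abs{c_{mj\nu}}(1+\abs m)4^{\abs m}e^{r\abs j+\sigma\abs\nu}.
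\]
For $\upsilon\in\C$ with $\abs\upsilon\le1$, one checks on monomials that
\begin{equation}\label{trace}
 \Norm{f(e^{i\theta}\upsilon)}_\cW\le\Norm f_0+\Norm{f_\theta}_0,\qquad
 \Norm{f(e^{i\theta})-f(e^{i\theta}\upsilon)}_\cW\le\abs{1-\upsilon}\Norm f_* .
\end{equation}
A shift of contour shows that tame periodic functions have bounded norm. Hence $\partial_z^kE=O_0(\eps^k)$, $\partial_z^kK=O_0(\eps^{k+1})$ and $\partial_z^kM=O_0(\eps^{k+2}\ell)$.

Let $P_N$ keep the terms with $\alpha+\beta,\abs m,\abs j,\abs\nu\le N$. On its range, $\partial_z$ has norm at most $\delta$ and $\partial_t$ has norm at most $\eps\ell\delta$. If $\Norm f_0\le\eps^{-C}$, then $(1-P_N)f$ and its derivatives are negligible for $\abs y\le2$. The same holds in $\cW$.

We take all the unknowns in the range of $P_N$, with $\zeta,\varrho,\Omega,W,b$ real-valued and with $\bar y\xi,\zeta,\varrho,\Omega,W,b$ invariant under $\Lambda$. We require $\Pi\zeta=0$ and $\xi=\xi^\circ+\xi^\dagger$, where $\xi^\circ$ contains only monomials with $\alpha\ge1$ and $\alpha-\beta\ne1$, and
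\[
 \xi^\dagger=\sum_{n\ge1}c_n(s,\tau)\,\bar y^n .
\]
In particular $Y=0$ at $y=0$. These conditions define a finite-dimensional real vector space, and all the operations below respect reality and invariance. Let $\mathcal K$ be the compact convex subset where
\begin{gather*}
 \Norm{\xi^\circ}_*+\Norm\zeta_*\le C_1\eps,\qquad \Norm{\xi^\dagger}_*+\Norm b_0\le C_2\eps,\\
 \Norm\varrho_1+\Norm\Omega_1+\Norm W_1\le\eps^{7/5},\qquad\Norm W_0\le\eps^{9/5}.
\end{gather*}
The letter $C_0$ stands for constants independent of $C_1$ and $C_2$. The symbols $O$ and $o$ may depend on $C_1$ and $C_2$.

\begin{lemma}\label{lemExpand}
On $\mathcal K$, with $\dv$ and $\curl$ acting in $y$,
\begin{align}
 J&=1+\partial_A(A\varrho)+\dv\xi+\zeta_z+(K\times y)\cdot\e+J_2,\label{expJ}\\
 \mathcal C&=2+2\partial_A\bigl(A(\varrho+\Omega)\bigr)+\partial_\theta\curl\xi+2\dv\xi+2M\cdot\e+O_0(\eps^2\ell\delta),\label{expC}\\
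 q&=\partial_AW+O_0(\eps^2\ell),\label{expq}
\end{align}
where $J_2$ and $\partial_\theta J_2$ are $O_0(\eps^2)$. Moreover,
\begin{equation}\label{expP}
 \partial_\theta^{-1}\Pi^\perp(iy\cdot\mathcal P)=\zeta_\theta+O_1(\delta\eps).
\end{equation}
\end{lemma}

\begin{proof}
Since $\tilde Y=O_*(\eps)$, we have
\begin{align}
 S&=\e+K\times y+\tilde Y_z+O_*(\eps^2),\notag\\
 U&=iy+\tilde Y_\theta+i\Omega y+W\e+M\times y+O_1(\eps^2\ell\delta).\label{expU}
\end{align}
The $z$-derivatives of the remainders obey the same bounds. The vectors $K\times y$ and $K\times iy$ are parallel to $\e$.

Expanding the determinant gives \eqref{expJ}. To first order, $\mathcal C-2$ is the sum of the curl of the horizontal part of $U-iy$ and the divergence of the horizontal part of $\tilde Y$. Since $\curl\xi_\theta=\partial_\theta\curl\xi+\dv\xi$, this gives \eqref{expC}. In the same way,
\[
 \mathcal P=\nabla_y(\zeta_\theta+W)-\partial_z\bigl(\xi_\theta+i\xi+i(\varrho+\Omega)y\bigr)+O_0(\eps^2\ell).
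\]
The map $\mathcal P\mapsto q$ is bounded for $\Norm\cdot_0$, and the terms containing $\xi,\zeta,\varrho,\Omega$ do not contribute to $\Pi(y\cdot\mathcal P)$. This proves \eqref{expq}. Finally,
\[
 iy\cdot\mathcal P=\partial_\theta(U\cdot S)-U\cdot S_\theta-(M\times\e+\nabla_zU)\cdot Y_\theta .
\]
Here $U\cdot S=\zeta_\theta+O_1(\delta\eps)$. Both $S_\theta$ and $\nabla_zU$ equal $K\times iy+O_1(\delta\eps)$, and both $U$ and $Y_\theta$ equal $iy+O_1(\eps)$. The last two products are therefore $O_1(\delta\eps)$, and \eqref{expP} follows.
\end{proof}

\subsubsection{Step 2: The non-axisymmetric modes}

Define $R_1,R_2,R_3$ by
\begin{gather*}
 \Pi^\perp J=\dv\xi+R_1,\qquad \Pi^\perp\mathcal C=\partial_\theta\curl\xi+2\dv\xi+R_2,\\
 \partial_\theta^{-1}\Pi^\perp(iy\cdot\mathcal P)=\zeta_\theta+R_3 .
\end{gather*}
These functions have zero average in $\theta$. Since $N\eps^2\ell\delta=\eps\ell^{-1/3}$, Lemma~\ref{lemExpand} yields
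\[
 \Norm{\partial_\theta^2P_NR_1}_0\le C_0\eps+o(\eps),\qquad \Norm{\partial_\theta P_NR_2}_0+\Norm{R_3}_1=o(\eps).
\]
Let $\partial$ be the complex derivative with respect to $y$. Then $2\partial\xi=\dv\xi+i\curl\xi$ and $\partial\xi^\dagger=0$. Put $\partial^{-1}(y^\alpha\bar y^\beta)=y^{\alpha+1}\bar y^\beta/(\alpha+1)$. Because $\alpha+\beta+2\le(\alpha+1)(2+\abs{\alpha-\beta})$, we have $\Norm{\partial^{-1}f}_*\le C_0\Norm{f_{\theta\theta}}_0$ whenever $\Pi f=0$. We set
\[
 \hat\xi^\circ=\tfrac12\partial^{-1}P_N\bigl(-R_1+i\partial_\theta^{-1}(2R_1-R_2)\bigr),\qquad
 \hat\zeta=-\partial_\theta^{-1}R_3 .
\]
Then $\Norm{\hat\xi^\circ}_*+\Norm{\hat\zeta}_*\le C_0\eps+o(\eps)$. We fix $C_1$ larger than this $C_0$.

\subsubsection{Step 3: The axisymmetric modes}

The ratio of the temporal to the axial frequency can take any value. The next lemma is uniform in this ratio, because it imposes no boundary condition.

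\begin{lemma}\label{lemArea}
Let $(\lambda,k)\in\R^2\setminus\{0\}$, and let $F_1,F_2,G_1,G_2$ be polynomials in $A$. The system
\begin{equation}\label{area}
\begin{aligned}
 \lambda\bigl(\partial_A(A\varrho)+G_1\bigr)+k(W+F_1)&=0,\\
 \lambda(\partial_AW+G_2)+k(-\varrho+F_2)&=0
\end{aligned}
\end{equation}
has a power series solution which is linear in the data, depends on $(\lambda,k)$ only through their ratio, and satisfies
\[
 \Norm\varrho_{1/2}+\Norm W_{1/2}\le C\bigl(\Norm{F_1}_1+\Norm{F_2}_1+\Norm{G_1}_0+\Norm{G_2}_0\bigr)
\]
with an absolute constant $C$. If $k=0$, then $W(0)=0$.
\end{lemma}

\begin{proof}
The case $\lambda=0$ is trivial. Otherwise write $W=\sum4^{-2a}x_{2a}A^a$ and $\varrho=\sum4^{-2a-1}x_{2a+1}A^a$. With $d_n=\frac14(\lfloor n/2\rfloor+1)$, the system becomes
\[
 \lambda d_nx_{n+1}+(-1)^nkx_n=\lambda d_ng_n+kf_n\qquad(n\ge0),
\]
where $\sum(n+1)(\abs{f_n}+\abs{g_n})$ is bounded by a multiple of the norm of the data. Let $n_*$ be the first index with $\abs\lambda d_n\ge\abs k$. We set $x_{n_*}=0$. We solve the $n$-th equation for $x_{n+1}$ if $n\ge n_*$, and for $x_n$ if $n<n_*$.

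By linearity, it is enough to consider data supported at a single index $n$, with $\abs{f_n}+\abs{g_n}=1$. The only nonzero coefficients then satisfy, for $p\ge0$,
\[
 \abs{x_{n+1+p}}\le\prod_{i=1}^p\frac{d_n}{d_{n+i}}\quad\text{if }n\ge n_*,\qquad
 \abs{x_{n-p}}\le\prod_{i=1}^p\frac{d_{n-i}}{d_n}\quad\text{if }n<n_* .
\]
Since $\abs{d_{n\pm i}-d_n}\ge(i-1)/8$, both products are at most $C\exp(-cp/\sqrt{n+1})$. Hence $\sum_{m}(m+1)^{1/2}\abs{x_{m}}\le C(n+1)$.
\end{proof}

Define $F_0,G_1,G_2$ by
\[
 \Pi\mathcal C-2=2\partial_A\bigl(A(\varrho+\Omega-F_0)\bigr),\quad
 \Pi J=1+\partial_A(A\varrho)+G_1,\quad q=\partial_AW+G_2,
\]
and set $F_1=(\Pi J-1)W$ and $F_2=F_0+qW$. By Lemma~\ref{lemExpand}, $F_0=O_1(\eps^2\ell)$ and $G_1,G_2=O_0(\eps^2\ell)$. The products $(\Pi J-1)W$ and $qW$ are $O_0(\eps^{16/5})$, so that $P_NF_1$ and $P_NF_2$ are $O_1(\eps^2\ell)$.

Equations \eqref{eqSlow} say that $\Omega=F_0-\varrho$ and that each Fourier mode $(j,\nu)$ satisfies \eqref{area} with $(\lambda,k)=(\mu\nu,\eps j)$. We define $\hat\varrho$ and $\hat W$ mode by mode through Lemma~\ref{lemArea}, applied to the data truncated by $P_N$. We use $(\lambda,k)=(\mu\nu,\eps j)$ if $j\ne0$, and $(\lambda,k)=(1,0)$ if $j=0$. We set $\hat\Omega=F_0-\hat\varrho$.

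These three functions are $O_{1/2}(\eps^2\ell)$. Their truncations are thus $O_0(\eps^2\ell)$ and $O_1(\eps^{3/2}\ell)$, which is better than $\mathcal K$ requires.

\subsubsection{Step 4: Matching with the Biot--Savart law}

\begin{lemma}\label{lemBS}
On $\mathcal K$ and for $\abs y=1$,
\[
 \bigl\lVert E^{-1}\BS[\omega^a]\circ X-iy-\tfrac\ell2K\bigr\rVert_\cW\le C_0(1+C_1)\eps+o(\eps).
\]
\end{lemma}

\begin{proof}
Let $y=e^{i\theta}$. We write the integration point as $(y',z')=(e^{i\theta}\upsilon,z+\varsigma)$, with $\abs\upsilon\le1$ and $\abs\varsigma\le\pi/\eps$, and we mark values at this point by a prime. For fixed $(\upsilon,\varsigma)$, all the estimates below are in $\cW$. Put $d=(\abs{1-\upsilon}^2+\varsigma^2)^{1/2}$, so that $\iint d^{-2}\le C_0$.

Let $Q=E^{-1}E'$ and $\mathbf c=E^{-1}(\Gamma-\Gamma')$. Since $\omega^a\,dx=2(X_z-qX_\theta)\,dy\,dz$,
\begin{equation}\label{BSint}
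 E^{-1}\BS[\omega^a]\circ X=\frac1{2\pi}\iint\frac{Q(S'-q'Y'_\theta)\times\Delta}{(\Delta\cdot\Delta)^{3/2}},\qquad \Delta=\mathbf c+Y-QY' .
\end{equation}
By Taylor's formula, with constants $C_0$,
\[
 Q=I+\varsigma K\times{}+O(\eps^2\varsigma^2),\qquad
 \mathbf c=-\varsigma\e-\tfrac12\varsigma^2K\times\e+O(\eps^2\abs\varsigma^3).
\]
We split $\Delta=\mathbf c+\mathbf z+\math f$, where
\[
 \mathbf z=y-y'+\xi^\dagger(y,z)-\xi^\dagger(y',z).
\]
The rest $\mathbf f$ consists of an increment of $\tilde Y-\xi^\dagger$ in $y$, an increment of $\tilde Y$ in $z$, and $(I-Q)Y'$. By \eqref{trace} and the bound $\tilde Y_z=O_*(\delta\eps)$,
\[
 \Norm{\mathbf f}_\cW\le\bigl(C_0(1+C_1)\eps+o(\eps)\bigr)d,\qquad \Norm{S'-q'Y'_\theta-\e}_\cW\le C_0\eps+o(\eps).
\]

For $0\le\lambda\le1$, let $\rho_\lambda=\lambda\,\mathbf c\cdot\mathbf c+(1-\lambda)\varsigma^2+\abs{1-\upsilon}^2$. The function $d^{-2}\rho_\lambda$ is tame, uniformly in the parameters. Its real part is bounded below by a positive constant, by (P1) and the smallness of $r$. By the binomial series, every element within $o(d^2)$ of $\rho_\lambda$ has powers $-\frac32$ and $-\frac52$ bounded by $C_0d^{-3}$ and $C_0d^{-5}$. This applies to all the denominators that occur below, since $\mathbf c\cdot(y-y')=O(\eps\varsigma^2)$ and $\mathbf z=y-y'+O(\eps\abs{1-\upsilon})$.

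Up to an error allowed by the statement, we may thus replace $\Delta$ by $\mathbf c+\mathbf z$ and $S'-q'Y_\theta'$ by $\e$ in \eqref{BSint}. With constants $C_0$,
\begin{align*}
 Q\e\times(\mathbf c+\mathbf z)&=i\mathbf z+\tfrac12\varsigma^2K+O(\eps\abs\varsigma+\eps^2\abs\varsigma^3),\\
 (\mathbf c+\mathbf z)\cdot(\mathbf c+\mathbf z)&=\varsigma^2+\mathbf z\bar{\mathbf z}+O(\eps d^3).
\end{align*}
The integrand is therefore $(i\mathbf z+\frac12\varsigma^2K)(\varsigma^2+\mathbf z\bar{\mathbf z})^{-3/2}$, up to an error $C_0(\eps d^{-2}+\eps^2)$ whose integral is at most $C_0\eps$. As $\iint\varsigma^2d^{-3}=2\pi\ell+O(1)$, we are left, up to $C_0\eps$, with
\[
 \frac\ell2K+\frac i\pi\int_{\abs{y'}<1}\frac{dy'}{\bar{\mathbf z}} .
\]

For $\xi^\dagger=0$, the last term equals $iy$. Its part which is linear in $\xi^\dagger$ vanishes, because
\[
 \int_{\abs{y'}<1}\frac{y^n-y'^n}{(\bar y-\bar y')^2}\,dy'=\pi y^n\bar y^{-2}-\pi\bar y^{-n-2}=0\qquad\text{for }\abs y=1 .
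\]
The first equality is obtained by expanding in powers of $\bar y'/\bar y$ for $\abs y>1$ and passing to the limit. The higher-order terms are $O(\eps^2)$.
\end{proof}

By Lemma~\ref{lemHarm}, $H[b_0+b]\circ X=b_0+b+o(\eps)$ in $\cW$. Combining this with \eqref{expU}, Lemma~\ref{lemBS} and the definition of $b_0$, we obtain $R=\xi^\dagger_\theta-E^{-1}b$ up to $C_0(1+C_1)\eps+o(\eps)$. Hence
\[
 \Pi^\perp(R\cdot Y_\theta)=(\xi^\dagger_\theta-E^{-1}b)\cdot iy+R_4,\qquad \Pi(R\cdot S)=-E^{-1}b\cdot\e+R_5,
\]
with $\Norm{R_4}_\cW+\Norm{R_5}_\cW\le C_0(1+C_1)\eps+o(\eps)$. On the circle, $\xi^\dagger_\theta\cdot iy=-\sum_n n\re(c_n\bar y^{n+1})$. The equations
\[
 (\hat\xi^\dagger_\theta-E^{-1}\hat b)\cdot iy=-R_4,\qquad E^{-1}\hat b\cdot\e=R_5
\]
thus have a unique solution. The modes $\abs m\ge2$ determine $\hat\xi^\dagger$, and the modes $\abs m\le1$ determine $\hat b$. Moreover $\Norm{\hat\xi^\dagger}_*+\Norm{\hat b}_0\le C_0(1+C_1)\eps+o(\eps)$. We fix $C_2$ larger than this $C_0(1+C_1)$.

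\subsubsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thmApprox}]
Send each unknown to $P_N$ of its new value. By Steps 2 to 4, this is a continuous map of $\mathcal K$ into itself when $\eps$ is small. By Brouwer's theorem it has a fixed point. Every truncation produces a negligible error, so the fixed point satisfies \eqref{eqFast}--\eqref{eqBdry} up to negligible terms. By our choice for $j=0$, the integral $\int q\,dz$ is negligible and $\int W(0,z,t)\,dz=0$. Properties (i) and (ii) follow.

We now show that $ER=u\circ X$, where $u=v-\BS[\omega^a]-H[b_0+b]$, is negligible on $\cT_1$. First,
\[
 J\,(\dv v)\circ X=J_t+(1+\Omega)J_\theta+(WJ)_z
\]
is negligible. Next, $X^*\curl v$ is closed and $\mathcal C-2$ is negligible. So $\mathcal P$ is a gradient in $y$, up to a negligible term. The last equation in \eqref{eqFast} then shows that $\mathcal P-2qy$ is negligible. Hence $\dv u$ and $\curl u$ are negligible on $D(t)$.

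Let $\phi(\cdot,z)$ be the primitive of the $1$-form $X^*u$ along the rays of the cross-section, normalized to have zero average on $\abs y=1$. Since $d(X^*u)$ is negligible, so are the $dy$-components of $X^*u-d\phi$ and the $y$-gradient of its $dz$-component. By the second equation in \eqref{eqBdry}, the $dz$-component is negligible as well. By the first one, $\phi$ is negligible on $\abs y=1$. Thus $\phi\circ X^{-1}$ has negligible Laplacian and negligible boundary values. The domain $D(t)$ has bounded geometry and a bounded Poincar\'e constant for the Dirichlet problem. Elliptic regularity shows that $\phi$, and hence $u$, is negligible.

It remains to replace $H[b_0+b]$ by the gradient of a polynomial. We first compute its circulation along $\Gamma$. By (P3),
\[
 \oint_\Gamma v=\int\bigl(\Gamma_t\cdot\Gamma_z+W(0,z,t)\bigr)dz=2\pi n_0-\Theta .
\]
Let $\alpha_\Gamma$ be the Biot--Savart field of the unit filament carried by $\Gamma$. It is a closed $1$-form away from $\Gamma$, and its periods are linking numbers. Therefore $X^*\alpha_\Gamma$ is cohomologous to $\frac{d\theta}{2\pi}+(n_0-\frac\Theta{2\pi})\frac{ds}{2\pi}$. The form $X^*\omega^a$ is closed and vanishes on the tori where $A$ is constant. By the symmetry of the Biot--Savart kernel and Stokes' formula,
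\[
 \oint_\Gamma\BS[\omega^a]=\int_{D(t)}\omega^a\wedge\alpha_\Gamma=2\pi n_0-\Theta-\iint q\,dA\,dz .
\]
So the circulation of $H[b_0+b]$ is negligible. After subtracting a negligible multiple of $H[\Gamma_z]$, we obtain the gradient of a harmonic function.

For $t\in[0,T_\eps]$ and $\abs{\im s}\le r$, we have $b_0+b=O(\eps)$ by (P4). By \eqref{CK}, this gradient is $O(\eps)$ on a closed tube of radius $cr/\eps$ around $\Gamma$. The Runge--Walsh theorem \cite{Gardiner} states that a function harmonic near a compact subset of $\R^3$ with connected complement is a uniform limit there of harmonic polynomials. We apply it on this tube at finitely many times, use a partition of unity in $t$, and decrease $c$. This gives $h$ satisfying (iii) and (iv).
\end{proof}

\section{Stability of almost rigid cores}\label{secStab}

In this section we find an exact solution close to the one of Theorem~\ref{thmApprox}. We write $D_0=D(0)$ and $\omega_0=\omega^a(0)$. The letter $P$ stands for any fixed power of $1/\eps$.

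Let $\Psi_t:D_0\to D(t)$ be the flow of $v$. In the coordinates $X$ it is given by the triangular system $\dot A=0$, $\dot z=W$, $\dot\theta=1+\Omega$. Since $T_\eps W_z=O(1)$, the derivatives of $\Psi_t^{\pm1}$ of each order are bounded by $P$. By Theorem~\ref{thmApprox}(ii), the transported $2$-form $\bar\omega=\Psi_{t*}\omega_0$ differs from $\omega^a$ by a negligible term on $D(t)$.

\begin{theorem}\label{thmPatch}
For small $\eps$ there exists $\Phi\in C^1([0,T_\eps];H^3(D_0))$ such that
\begin{equation}\label{Lagr}
 \partial_t\Phi=\bigl(\BS[\Phi_*\omega_0]+\nabla h\bigr)\circ\Phi,\qquad\Phi(0)=\mathrm{id},
\end{equation}
and $\Phi=(\mathrm{id}+\eta)\circ\Psi_t$ with $\Norm\eta_{H^3(D(t))}\le\eps^2$. The field $\BS[\Phi_*\omega_0]$ is Lipschitz on $\R^3$, uniformly in $t$.
\end{theorem}

We shall use the classical transmission estimate: the operators $\partial_i\partial_j\Delta^{-1}$ are bounded on
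\[
 \mathcal H^k=H^k(D(t))\oplus H^k(\R^3\setminus D(t)).
\]
It follows from the $L^2$ bound by differentiating tangentially and using the equation on each side of $\partial D(t)$. The constants are uniform, because $\partial D(t)$ has bounded geometry. In particular, Theorem~\ref{thmApprox}(iii) holds with $\bar\omega$ in place of $\omega^a$.

\subsection{The linearized equation}

Let $\mathbb P$ be the Leray projector of $\R^3$, and let $[v,\eta]=v\cdot\nabla\eta-\eta\cdot\nabla v$. A displacement $\eta$ changes the vorticity to first order by $\curl(\eta\times\bar\omega)$, with $\bar\omega$ extended by zero. The linearized equation is therefore
\begin{equation}\label{lin}
 \eta_t+[v,\eta]=w\quad\text{in }D(t),\qquad w=w[\eta]=\mathbb P(\eta\times\bar\omega).
\end{equation}
After pulling back by $\Psi_t$, it is a linear ordinary differential equation in each space $H^k(D_0)$.

\begin{proposition}\label{propLin}
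For $0\le t'\le t\le T_\eps$, the solutions of \eqref{lin} satisfy
\[
 \Norm{\eta(t)}_{H^3(D(t))}\le Pe^{C\eps(t-t')}\Norm{\eta(t')}_{H^3(D(t'))}.
\]
\end{proposition}

\subsubsection{Step 1: Localization of the energy}

\begin{lemma}\label{lemWeight}
Let $\rho=\dist(\cdot,\Gamma)$. For every $\eta\in L^2(D(t))$, the field $w=w[\eta]$ satisfies
\[
 \int_{\rho<1/\eps}(1+\rho)\abs w^2\le C\int_{\R^3}\abs w^2 .
\]
\end{lemma}

\begin{proof}
Outside $D(t)$, $w=\nabla\phi$ with $\phi$ single-valued. In the coordinates $X$, let $\bar\phi(z)$ be the mean of $\phi$ over $1<\abs y<2$. We extend $\phi$ to $\abs y<1$ by $\bar\phi+\chi(\abs y)\bigl(\phi(y/\abs y^2,z)-\bar\phi\bigr)$, where $\chi$ vanishes on $[0,\frac12]$ and $\chi(1)=1$. By the Poincar\'e inequality in the annulus, $\Norm{\nabla\phi}_{L^2(\R^3)}\le C\Norm w_{L^2}$.

The field $f=w-\nabla\phi$ is then supported in $D(t)$, and it satisfies $\Norm f_{L^2}\le C\Norm w_{L^2}$ and $w=\mathbb Pf$. Let $\Sigma=\{a<\rho<2a\}$ with $4\le a\le1/\eps$. By (P1),
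\[
 \sup_{x\in\Sigma}\int_{D(t)}\frac{dx'}{\abs{x-x'}^3}\le\frac C{a^2},\qquad
 \sup_{x'\in D(t)}\int_\Sigma\frac{dx}{\abs{x-x'}^3}\le C .
\]
Schur's test gives $\int_\Sigma\abs w^2\le Ca^{-2}\Norm f_{L^2}^2$. It remains to sum over dyadic values of $a$.
\end{proof}

\subsubsection{Step 2: The energy estimate}

\begin{lemma}\label{lemEnergy}
The solutions of \eqref{lin} satisfy $\frac d{dt}\Norm w_{L^2(\R^3)}^2\le C\eps\Norm w^2_{L^2(\R^3)}$.
\end{lemma}

\begin{proof}
We first extend $v$ from $D(t)$ to $\R^3$ by a field that keeps rotating almost rigidly. In the tubular coordinates $x=\Gamma+Ey$, let
\[
 v_0=\chi(\eps\abs y)\bigl(\Gamma_t+E(iy)\bigr),
\]
where $\chi$ is a fixed cut-off with small support, equal to $1$ near $0$. In these coordinates the Euclidean metric is $\abs{dy}^2+(1+(K\times y)\cdot\e)^2dz^2$, and $E(iy)$ is the field $\partial_\theta$. Since $\Gamma_t=O(\eps\ell)$ and $\Gamma_{tz}=O(\eps^2\ell)$, the symmetric gradient satisfies $\abs{\Def v_0}\le C\eps(1+\rho)$.

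By Theorem~\ref{thmApprox}(i), $v-v_0=O(\eps)$ in $C^1(X(\cT_2))$. We cut off this difference outside $D(t)$ and add it to $v_0$. This gives a smooth field $\tilde v$, supported in $\{\rho<1/\eps\}$, such that
\begin{equation}\label{strain}
 \tilde v=v\quad\text{on }D(t),\qquad\abs{\Def\tilde v}\le C\eps(1+\rho).
\end{equation}

Let $\tilde\Psi_t$ be the flow of $\tilde v$. Let $g_t$ and $\alpha_t$ be the pull-backs by $\tilde\Psi_t$ of the Euclidean metric and of the $1$-form $\eta\times\bar\omega=-\iota_\eta\bar\omega$. Then
\[
 \Norm w^2_{L^2}=\min_\phi\Norm{\alpha_t-d\phi}^2_{L^2(g_t)},
\]
and the minimum is attained when $\alpha_t-d\phi=\tilde\Psi_t^*w$. Since $\bar\omega$ is transported, \eqref{lin} gives $\partial_t\alpha_t=\tilde\Psi_t^*(w\times\bar\omega)$. The space of exact forms does not depend on $t$. The derivative of the minimum is thus the partial derivative at the minimizer:
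\[
 \frac d{dt}\Norm w_{L^2}^2=\int_{\R^3}\Bigl(2(w\times\bar\omega)\cdot w+\abs w^2\dv\tilde v-2\,w\cdot(\Def\tilde v)w\Bigr).
\]
The first term vanishes pointwise. The others are bounded by \eqref{strain} and Lemma~\ref{lemWeight}.
\end{proof}

Integrating \eqref{lin} along $\Psi_t$, we deduce that
\begin{equation}\label{L2}
 \Norm{\eta(t)}_{L^2}\le Pe^{C\eps(t-t')}\Norm{\eta(t')}_{L^2}.
\end{equation}

\subsubsection{Step 3: Higher derivatives}

\begin{proof}[Proof of Proposition~\ref{propLin}]
On $\cT_1$, take the fields $\partial_\theta$ and $\partial_z$, and the products of $1-A$ with two smooth fields spanning the cross-sections. Push them forward by $\Psi_t\circ X(\cdot,0)$. The resulting fields are tangent to $\partial D(t)$, and the associated Lie derivatives commute with $\partial_t+[v,\cdot\,]$. Let $Z^\beta$ denote a product of $\abs\beta$ of these Lie derivatives. For $0\le i\le3$, set
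\[
 \mathcal N_i(\eta)=\sum_{\abs\beta\le3-i}\Norm{Z^\beta\eta}_{H^i(D(t))}.
\]
We show by induction on $i$ that $\mathcal N_i(\eta)$ and $\mathcal N_i(w)$ are bounded by the right-hand side in the proposition.

Extend the four fields smoothly to $\R^3$, with compact support and polynomial bounds. They commute with multiplication by $\mathbf 1_{D(t)}$. Their iterated commutators with $\mathbb P$ are operators of order zero, with norm at most $P$ on $L^2$. Hence
\[
 \Norm{Z^\beta w[\eta]-w[Z^\beta\eta]}_{L^2}\le P\sum_{\abs{\beta'}<\abs\beta}\Norm{Z^{\beta'}\eta}_{L^2}.
\]
So $Z^\beta\eta$ solves \eqref{lin} with a source of lower order. The case $i=0$ follows from \eqref{L2} and Duhamel's formula, by induction on $\abs\beta$.

Let now $i\ge1$. In $D(t)$ we have $\dv w=0$ and
\[
 \curl w=[\bar\omega,\eta]-\bar\omega\dv\eta,\qquad(\partial_t+v\cdot\nabla)\dv\eta=\eta\cdot\nabla\dv v .
\]
At each point, at least two of our fields are independent. The gradient of a vector field is determined by two independent directional derivatives, the divergence and the curl. Moreover, $\bar\omega$ is a combination of the first two fields. All the coefficients involved are smooth, with polynomial bounds. Consequently,
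\[
 \mathcal N_i(w)\le P\Bigl(\mathcal N_{i-1}(w)+\mathcal N_{i-1}(\eta)+\Norm{\eta(t')}_{H^3}+\int_{t'}^t\mathcal N_{i-1}(\eta)\Bigr).
\]
By \eqref{lin}, we also have $\mathcal N_i(\eta)\le P\Norm{\eta(t')}_{H^3}+P\int_{t'}^t\mathcal N_i(w)$. This completes the induction.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem~\ref{thmPatch}]
With $\Phi=(\mathrm{id}+\eta)\circ\Psi_t$, equation \eqref{Lagr} becomes
\[
 \eta_t+v\cdot\nabla\eta=\mathcal F(\eta)+\nabla h\circ(\mathrm{id}+\eta)-v,\qquad
 \mathcal F(\eta)=\BS[(\mathrm{id}+\eta)_*\bar\omega]\circ(\mathrm{id}+\eta).
\]
We claim that $\mathcal F$ is analytic on a ball of radius $1/P$ of $H^3(D(t))$, with values in the same space, and that its complex extension is bounded by $P$.

Extend $\eta$ to $H^3(\R^3)$ by a bounded linear operator, so that $\mathrm{id}+\eta$ is a diffeomorphism of $\R^3$. By the chain rule,
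\[
 (\dv\mathcal F,\curl\mathcal F)=\Bigl(0,\frac{(I+\nabla\eta)\bar\omega}{\det(I+\nabla\eta)}\Bigr)+L(\nabla\eta)\nabla\mathcal F,
\]
where $L$ is a rational function with $L(0)=0$. We invert the div--curl system by the operators $\partial_i\partial_j\Delta^{-1}$. Since $\mathcal H^2$ is an algebra, the resulting Neumann series for $\nabla\mathcal F$ converges in $L^2$ and in $\mathcal H^2$, also for complex $\eta$. Together with the Sobolev bound for $\mathcal F$ in $L^6$, this proves the claim. It also shows that $\nabla\mathcal F$ is bounded on $\R^3$.

In $D(t)$ we have $\mathcal F(0)=\BS[\bar\omega]$ and $\mathcal F'(0)\eta=w[\eta]+\eta\cdot\nabla\BS[\bar\omega]$. By Theorem~\ref{thmApprox}(iii)--(iv) and Cauchy's estimates, the equation is \eqref{lin} with a locally Lipschitz source whose $H^3$ norm is at most $P(e^{-\sigma N}+\Norm\eta^2_{H^3})$.

It is an ordinary differential equation in $H^3(D_0)$. Let $m(t)$ be the maximum of $\Norm\eta_{H^3}$ on $[0,t]$, for the local solution with $\eta(0)=0$. As long as $m\le1/P$, Proposition~\ref{propLin} gives
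\[
 m\le P\exp\Bigl(\frac C{\eps\ell}\Bigr)\Bigl(\exp\Bigl(-\frac1{\eps\ell^{23/30}}\Bigr)+m^2\Bigr).
\]
By continuity, $m\le e^{-\sigma N/2}$ when $\eps$ is small. The solution therefore exists up to $T_\eps$.
\end{proof}

\section{Smooth solutions of the Euler equation}\label{secSmooth}

In this section $\eps$ is small and fixed, and constants may depend on it.

\subsection{Smoothing the edge of the core}

Let $\chi_n$ be smooth functions with values in $[0,1]$, equal to $1$ on $[0,1-1/n]$ and to $0$ near $1$. We regard $A$ as a function on the compact set $D_0$. Since $\omega_0\cdot\nabla A=0$, the field $\chi_n(A)\omega_0$ is divergence-free and belongs to $C^\infty_c(\R^3)$.

Let $\mathbf h$ be a smooth, compactly supported, divergence-free field which equals $\nabla h$ on an open ball containing all the sets $\Phi(D_0,t)$. Consider
\begin{equation}\label{EulerH}
 \partial_tu_n+(u_n+\mathbf h)\cdot\nabla u_n+(\nabla\mathbf h)^{\mathsf T}u_n+\nabla p_n=0,\qquad\dv u_n=0,
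\end{equation}
with $u_n(0)=\BS[\chi_n(A)\omega_0]$. By the standard energy method, there is a smooth solution, which persists as long as $\nabla u_n$ is bounded. Its vorticity $\omega_n$ is transported by the flow $\Phi_n$ of $u_n+\mathbf h$, and $u_n=\BS[\omega_n]$.

\begin{proposition}\label{propSmooth}
For large $n$, the solution $u_n$ exists on $[0,T_\eps]$. Moreover $\Phi_n\to\Phi$ and $\omega_0\cdot\nabla\Phi_n\to\omega_0\cdot\nabla\Phi$, uniformly on $D_0\times[0,T_\eps]$.
\end{proposition}

Let $G=1/(4\pi\abs x)$. We use the commutator estimate of A.\,Bertozzi and P.\,Constantin \cite{BC}: if $f\in C^{1/2}(\R^3)$ and $g\in C_c^\infty(\R^3)$, then
\begin{equation}\label{BCest}
 \Bigl[\int\nabla^2G(x-x')\bigl(f(x)-f(x')\bigr)g(x')\,dx'\Bigr]_{C^{1/2}}
 \le C[f]_{C^{1/2}}\bigl(\Norm{\nabla^2(G*g)}_{\infty}+\Norm g_{\infty}\bigr).
\end{equation}

\begin{proof}
Choose a finite family $\mathcal Z$ of smooth divergence-free fields on $D_0$ which are tangent to the level sets of $A$ where $A\ge\frac12$, and at least two of which are independent at each point. One can take the cross products of $\nabla A$ with three constant vectors, together with curls supported in $\{A<\frac12\}$. Let $\mathcal Z'$ consist of $\mathcal Z$, of $\omega_0$, and of the brackets $[Z,\omega_0]$ with $Z\in\mathcal Z$. These fields are again divergence-free and tangent. For $n\ge3$ and $Z\in\mathcal Z'$, we thus have
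\begin{equation}\label{bracket}
 [Z,\chi_n(A)\omega_0]=\chi_n(A)[Z,\omega_0].
\end{equation}

For a volume-preserving embedding $F$ of $D_0$, define
\[
 m[F]=\sup\abs F+\sum_{Z\in\mathcal Z'}\Norm{F_*Z}_{C^{1/4}(F(D_0))}+\sup\Bigl(\sum_{Z,\tilde Z\in\mathcal Z}\abs{F_*Z\times F_*\tilde Z}\Bigr)^{-1}.
\]
Since $H^3\subset C^{1,1/2}$, the number $m_*=1+\sup_tm[\Phi(t)]$ is finite. Let $I_n\subset[0,T_\eps]$ be the largest interval containing $0$ on which $u_n$ exists and $m[\Phi_n]\le m_*$. The following bounds hold on $I_n$ and are independent of $n$.

For $Z\in\mathcal Z'$, put $Z_n=\Phi_{n*}Z$, and let $\psi_n=G*\omega_n$. Since $Z_n$ and $\omega_n$ are divergence-free, we have on $\Phi_n(D_0)$
\begin{equation}\label{striated}
\begin{split}
 Z_n\cdot\nabla\partial_i\psi_n={}&\partial_iG*[Z_n,\omega_n]\\
 &+\sum_k\int\partial_i\partial_kG(x-x')\bigl(Z_n^k(x)-Z_n^k(x')\bigr)\omega_n(x')\,dx'\\
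 &-\sum_k\int\partial_i\partial_kG(x-x')\bigl(Z_n(x)-Z_n(x')\bigr)\omega^k_n(x')\,dx' .
\end{split}
\end{equation}
If $Z\in\mathcal Z$, the right-hand side is bounded, by \eqref{bracket} and the bound on $m[\Phi_n]$. A symmetric $3\times3$ matrix is determined by its trace and its action on two independent vectors. Hence $\nabla^2\psi_n$ is bounded on $\Phi_n(D_0)$, and on $\R^3$ by the maximum principle. It follows that $u_n=\curl\psi_n$ and $\Phi_n^{\pm1}$ are uniformly Lipschitz.

By \eqref{bracket}, $[Z_n,\omega_n]$ is now bounded for every $Z\in\mathcal Z'$. We extend $Z_n$ with a comparable H\"older seminorm and apply \eqref{BCest} to \eqref{striated}. This gives $[Z_n\cdot\nabla u_n]_{C^{1/2}}\le C(1+[Z_n]_{C^{1/2}})$ on $\Phi_n(D_0)$. The material derivative of $Z_n$ is $Z_n\cdot\nabla(u_n+\mathbf h)$. By Gronwall's lemma, $Z_n\circ\Phi_n=Z\cdot\nabla\Phi_n$ is bounded in $C^{1/2}(D_0)$.

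The Lipschitz field $u=\BS[\Phi_*\omega_0]$ also solves \eqref{EulerH}, and $u_n(0)\to u(0)$ in $L^2$. The $L^2$ stability estimate and the Lipschitz bounds show that $u_n-u$ and $\Phi_n-\Phi$ tend to zero uniformly on $\R^3\times I_n$. By compactness, $Z\cdot\nabla(\Phi_n-\Phi)\to0$ uniformly on $D_0\times I_n$.

The difference quotients defining the $C^{1/4}$ seminorms in $m[\Phi_n]$ are uniformly small for close pairs of points, by the $C^{1/2}$ bound. They converge uniformly for the other pairs. Therefore $m[\Phi_n]\le m_*-\frac12$ on $I_n$ when $n$ is large. By continuity and the continuation criterion, $I_n=[0,T_\eps]$.
\end{proof}

\subsection{Desingularized filaments}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Take $n>1/\eps$ so large that $\mathbf h=\nabla h$ near the support of $\omega_n$ and that the two differences in Proposition~\ref{propSmooth} are less than $\eps$. The smooth divergence-free field $u_n+\nabla h$ transports its own curl $\omega_n$. It therefore solves \eqref{Euler} on $\R^3\times[0,T_\eps]$, with a smooth pressure.

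By Theorems~\ref{thmApprox}(i) and \ref{thmPatch}, a particle with label $A$ lies at distance $\sqrt A+O(\eps)$ from $\Gamma$. It carries the vorticity
\[
 \chi_n(A)\,\omega_0\cdot\nabla\Phi_n=\chi_n(A)\bigl(2\Gamma_z+O(\eps)\bigr).
\]
These constants are independent of $\eps$. The tube of radius $1-C\eps$ around $\Gamma$ is connected, meets $\Phi_n(D_0)$, and avoids $\Phi_n(\{A\ge1-\eps\})$. So it lies in the region where $\chi_n=1$.

Returning to the original units multiplies lengths by $\eps$, velocities by $\eps^{-1}$ and vorticities by $\eps^{-2}$. This gives (i). Property (ii) is Theorem~\ref{thmApprox}(iv), and the convergence of $\gamma_\eps$ is (P4).
\end{proof}

\appendix

\section{The reference motion}\label{appCurve}

We construct here the maps $\gamma_\eps,n_1,n_2$ satisfying (P1)--(P4). For a closed curve with a normal frame, let $\Theta=\oint dn_1\cdot n_2$. An integration by parts gives its first variation at a curve parametrized by arclength:
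\begin{equation}\label{torsion}
 \dot\Theta=-\int_\T\partial_s(\gamma_s\times\gamma_{ss})\cdot\dot\gamma\,ds .
\end{equation}
Choose a smooth normal frame along $\gamma$ on $\T\times I$. By \eqref{BF} and \eqref{torsion}, $\Theta$ is constant in time.

Let $g:\R\to I$ be smooth and $T'$-periodic, with $g(\tau)=\tau$ on $[0,T]$. Put $\gamma^0(s,\tau)=\gamma(s,g(\tau))$. Let $\gamma^1$ be the Fourier truncation of $\gamma^0$ at frequency $1/\sigma$. In the analytic case we truncate in $\tau$ only. Then $\gamma^1$ is tame, on a strip twice as wide as required. For real arguments, $\gamma^1-\gamma^0$ and its derivatives are $O(\sigma^k)$ for every $k$, which we write $O(\sigma^\infty)$. In the analytic case, this also holds for complex $s$. A tame frame is obtained by the Gram--Schmidt process from a fixed trigonometric polynomial close to the frame of $\gamma^0$.

By Taylor's formula, the functions
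\[
 \gamma^1_s\cdot\gamma^1_s-1,\qquad\Theta[\gamma^1]-\Theta,\qquad\gamma^1_\tau\cdot\gamma^1_s
\]
are $O(\sigma^\infty)$ on the strip. So is $\gamma^1_\tau-\gamma^1_s\times\gamma^1_{ss}$ for $\tau\in[0,T]$ and complex $s$.

We make three corrections. First, we add $a(\tau)\,\partial_s(\gamma^1_s\times\gamma^1_{ss})$, with $a$ chosen so that $\Theta$ recovers its constant value. By \eqref{torsion}, the implicit function theorem applies unless $\gamma_s\times\gamma_{ss}$ is independent of $s$ at some time. In that case the curve is a round circle. Since \eqref{BF} conserves $\int\abs{\gamma_{ss}}^2$, which only round circles minimize, $\gamma$ and $\gamma^1$ are then translating circles and no correction is needed. Second, we dilate each curve to length $2\pi$. Third, we reparametrize it by arclength. The last two operations do not change $\Theta$. Each correction is holomorphic, periodic and $O(\sigma^\infty)$ on a slightly smaller strip.

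Let $\gamma^2$ be the result. We set $\gamma_\eps(s,\tau)=\gamma^2(s+s_0(\tau),\tau)$, where
\[
 s_0(0)=0,\qquad 2\pi s_0'=\frac2\ell(2\pi n_0-\Theta)-\int_\T\gamma^2_\tau\cdot\gamma^2_s\,ds .
\]
The function $s_0$ is the sum of a linear function of slope $O(1/\ell)$ and a periodic function which is $O(\sigma^\infty)$. We shift the frame and the angle $\int_0^s\partial_sn_1\cdot n_2$ in the same way. Property (P2) holds because $\Theta$ is constant, and (P3) holds by the choice of $s_0$. Properties (P1) and (P4) follow from the estimates above and the compactness of $g(\R)$.

\section{Harmonic extension from a curve}\label{appHarm}

We first work in the original units. We use the coordinates $\gamma_\eps+a_1n_1+a_2n_2$, with $\tau$ as a parameter. Given $b(s,\tau)$, holomorphic in $s$, let $\phi$ solve $\Delta\phi=0$ with the Cauchy data
\[
 \phi=\int^sb\cdot\partial_s\gamma_\eps+a_1\,b\cdot n_1,\qquad\partial_{a_2}\phi=b\cdot n_2\qquad\text{on }\{a_2=0\}.
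\]
We set $H[b]=\nabla\phi$. This field is divergence-free and curl-free, it is linear in $b$, and it equals $b$ on the curve. By uniqueness, it is single-valued near the curve when $b$ is periodic.

Let $\abs{\im s_0}\le2r$, $\abs{\im\tau}\le2\sigma$ and $0<\varsigma\le r$. After a dilation by $1/\varsigma$ around $(s_0,0,0)$, the equation has uniformly bounded holomorphic coefficients on a fixed polydisc. The initial surface is uniformly non-characteristic. The linear Cauchy--Kovalevskaya theorem thus applies with uniform constants. In the units of Section~\ref{secApprox}, $H[b]$ is holomorphic on the complex ball $\abs{x-\eps^{-1}\gamma_\eps(s_0,\tau)}<c\varsigma/\eps$, it depends holomorphically on $\tau$, and on this ball
\begin{equation}\label{CK}
 \abs{H[b]}\le C\sup_{\abs{s-s_0}<\varsigma}\abs{b(s,\tau)} .
\end{equation}

\begin{lemma}\label{lemHarm}
On $\mathcal K$ and for $\abs y=1$, one has $\Norm{H[b_0+b]\circ X-b_0-b}_\cW=o(\eps)$.
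\end{lemma}

\begin{proof}
A periodic holomorphic function bounded by $1$ for $\abs{\im s}\le2r$, $\abs{\im\tau}\le2\sigma$ has norm at most $C\sigma^{-2}$ in $\cW$. Consider one mode $\beta e^{i(js+\nu\tau)}$ of $b$, and expand
\[
 e^{-i(js+\nu\tau)}H[\beta e^{i(js+\nu\tau)}](\Gamma+x)
\]
in powers of $x$. We apply \eqref{CK} with $\varsigma=1/N$. Since $\abs j\le N$, the coefficients of degree $n$ have norm at most $C\sigma^{-2}(C\delta)^n\abs\beta$. We substitute $x=EY$, which is bounded in $\cW$, and sum over the modes. This gives
\[
 \Norm{H[b]\circ X-b}_\cW\le C\delta\sigma^{-2}\Norm b_0=O(\eps\ell^{-7/15}).
\]
The same argument with $\varsigma=r$ gives $\Norm{H[b_0]\circ X-b_0}_\cW\le C\eps^2\ell\sigma^{-3}$.
\end{proof}

\end{document}
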